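\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}

\title[Stability of the contracting sphere]{On the stability of the contracting sphere blow-up for the three dimensional cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

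\begin{document}

\begin{abstract}
We consider radial solutions of the focusing cubic Schr\"odinger equation in $\R^3$. We prove that blow-up on a sphere of radius $(T-t)^{1/3}$ and thickness $(T-t)^{2/3}$ occurs for an open set of radial $H^1$ data, and that the solutions of this type built by Holmer, Perelman and Roudenko are stable under radial perturbations. This settles the radial part of a conjecture of Holmer and Roudenko. We also show that, once the sphere is subtracted, the solution converges in the critical space $H^{1/2}$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper deals with radial solutions of the \emph{focusing cubic Schr\"odinger equation}
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|^2u=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
Each $u_0\in H^1(\R^3)$ generates a unique maximal solution $u\in C([0,T),H^1)$. It depends continuously on $u_0$, belongs to $L^2_{loc}([0,T),L^\infty)$, and conserves the mass $\|u\|_{L^2}^2$ and the energy
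$$
E[u]=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .
$$
If $T<\infty$, then $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T$; see \cite{Caz}. The scale invariant Sobolev space is $\dot H^{1/2}$.

\subsection{Statement of the problem, historical review}

In 1975, Degtyarev, Zakharov and Rudakov \cite{DZR} proposed that a solution of \eqref{NLS} can concentrate on a thin spherical layer that falls into the origin. Across the layer the solution is a one dimensional soliton. The radius behaves like $(T-t)^{1/3}$ and the thickness like $(T-t)^{2/3}$. The scenario was found again by Holmer and Roudenko \cite{HR1}, and by Fibich, Gavish and Wang \cite{FGW}, whose simulations indicate that it persists under radial perturbations. Holmer and Roudenko conjectured in \cite{HR1} that these \emph{contracting spheres}, also called \emph{collapsing rings}, are stable under radial perturbations and unstable under nonradial ones. Our purpose is to prove the first assertion.

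\subsection{Setting and hypotheses}

For radial $u$, let $v(t,r):=ru(t,r)$, extended as an odd function of $r\in\R$. Up to a constant, $u\mapsto v$ is an isometry from $\dot H^\nu_{rad}(\R^3)$ onto the odd functions of $\dot H^\nu(\R)$, for $0\le \nu\le1$. Equation \eqref{NLS} becomes
\begin{equation}\label{veq}
iv_t+v_{rr}+r^{-2}|v|^2v=0 .
\end{equation}
This is a one dimensional equation in the medium $a(r)=r^{-2}$. For a soliton of width $\la$ placed at $r=\rho\gg\la$, the medium is \emph{slowly varying}.

Let $Q(y):=\sqrt2\sech y$, which solves $Q''-Q+Q^3=0$. Given $p=(\rho,\la,\beta,\gamma)$ with $\rho,\la>0$, we put
$$
y:=\frac{r-\rho}{\la},\qquad b:=\frac\la\rho,\qquad \mu:=\frac{\rho^2}{\la},\qquad (M_pf)(r):=\frac\rho\la\, e^{i(\gamma-\beta y)}f(y).
$$
Fix a smooth function $\zeta$ supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. We define
\begin{gather}
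P(y):=\zeta(by)\big(Q+bP_1\big),\qquad P_1:=\tfrac13(yQ-y^2Q')-i\beta y^2Q,\label{profile}\\
R_p:=M_pP,\qquad U_p(x):=\frac{R_p(|x|)}{|x|},\qquad \beta_*:=\frac1{\sqrt3}.\notag
\end{gather}
Thus $U_p$ is a shell of radius $\rho$, thickness $\la$, velocity $-2\beta/\la$ and mass $16\pi\mu(1+O(b))$.

\subsection{Previous analytic results}

Contracting spheres were constructed independently by Holmer, Perelman and Roudenko \cite{HPR}, for \eqref{NLS}, and by Merle, Rapha\"el and Szeftel \cite{MRS2}, for a range of powers and dimensions. Both constructions integrate the flow backwards from the singularity and produce special solutions. It is remarked in \cite{HPR} that one can also add a smooth function vanishing to high order at the origin. Both papers leave stability open, and \cite{MRS2} points to dispersion near the one dimensional soliton as the main obstacle.

Stability is known for other supercritical regimes. Rapha\"el \cite{Ra} treated blow-up on a fixed circle for the quintic equation in the plane. Holmer and Roudenko \cite{HR2} and Zwiers \cite{Zw} obtained blow-up of \eqref{NLS} on a fixed circle for open sets of axially symmetric data. Self-similar blow-up is stable for slightly supercritical powers \cite{MRS1}. Self-similar profiles for \eqref{NLS} were found by Donninger and Sch\"orkhuber \cite{DS} and by Dahne and Figueras \cite{DF}, and Li \cite{Li} developed a finite codimensional stability theory for such profiles. To our knowledge, there is no earlier stability theorem for a collapsing ring of a nonlinear Schr\"odinger equation, and no open set of radial data for \eqref{NLS} on which the singularity has been described.

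\subsection{Main Results}

\begin{thma}[Stable blow-up on a contracting sphere]
For every $K\ge1$ there exist $\rho_*,C>0$ with the following property. Assume that $p_0=(\rho_0,\la_0,\beta_0,\gamma_0)$ and $u_0\in H^1_{rad}(\R^3)$ satisfy
\begin{equation}\label{hyp}
0<\rho_0<\rho_*,\quad \frac1K\le\mu_0:=\frac{\rho_0^2}{\la_0}\le K,\quad|\beta_0-\beta_*|\le K\rho_0,\quad \|u_0-U_{p_0}\|_{H^1}<K .
\end{equation}
Then the solution of \eqref{NLS} with data $u_0$ blows up at a time $T\le C\rho_0^3$. Moreover, there are a $C^1$ curve $p(t)$ on $[0,T)$ and a number $\mu_*$, with $|\mu_*-\mu_0|\le C\rho_0$, such that the following holds as $t\to T$.
\begin{enumerate}
\item \emph{Dynamics of the sphere.}
$$
\rho^3=2\sqrt3\,\mu_*(T-t)(1+O(\rho)),\qquad \la=\frac{\rho^2}{\mu_*}(1+O(\rho)),\qquad\beta=\beta_*+O(\rho).
$$
\item \emph{Blow-up rate.} One has $\|\nabla(u(t)-U_{p(t)})\|_{L^2}\le C\rho^{-13/8}$ and $\la^2\|\nabla u(t)\|_{L^2}^2\to\frac{32\pi}3\mu_*$. In particular, $(T-t)^{2/3}\|\nabla u(t)\|_{L^2}$ has a finite positive limit.
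\item \emph{Convergence of the remainder.} There is $u^*\in H^{3/5}_{rad}(\R^3)$ such that
$$
u(t)-U_{p(t)}\to u^*\ \hbox{ in } H^{1/2}(\R^3),\qquad |u(t)|^2\rightharpoonup16\pi\mu_*\delta_0+|u^*|^2 .
$$
\end{enumerate}
\end{thma}

The data in \eqref{hyp} form an open subset of $H^1_{rad}$. The known solutions enter this set, and this gives the conjectured stability.

\begin{corb}[Radial stability of the contracting sphere solutions]
Let $u^\sharp$ be one of the solutions of \cite{HPR}, or a rescaling of it, written as a solution of \eqref{NLS} on $[0,T^\sharp)$ that blows up at $T^\sharp$. Every radial $u_0$ close enough to $u^\sharp(0)$ in $H^1$ generates a solution that blows up in finite time and satisfies \emph{(1)--(3)} near its blow-up time. As $u_0\to u^\sharp(0)$, the numbers $T$ and $\mu_*$ converge to those of $u^\sharp$.
\end{corb}

\begin{rem}
The perturbation in \eqref{hyp} need not be small, smooth or flat at the origin. Any radial $H^1$ function is allowed, provided the shell starts close enough to the origin. Note also that the mass $16\pi\mu_*$ absorbed by the singularity is not quantized.
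\end{rem}

\begin{rem}
By \cite{MRS2}, all radial blow-up solutions of \eqref{NLS} obey
$\int_t^T(T-t')\|\nabla u(t')\|_{L^2}^2dt'\le C(T-t)^{2/3}$. Theorem A shows that this rate is attained on an open set of radial data.
\end{rem}

\begin{rem}
We do not address the nonradial half of the conjecture. The proof uses that the one dimensional cubic soliton is reflectionless, so it does not cover the other powers considered in \cite{MRS2}.
\end{rem}

\subsection{Main ideas of the proof}

We start from the description of solitons in a slowly varying medium due to Mu\~noz \cite{Mu}: one corrects the soliton by a localized term, and the solvability conditions for this term give the dynamics of the parameters. The profile \eqref{profile} and the system of Section \ref{S3} are, up to normalization, those of \cite{Mu} for $a(r)=r^{-2}$. They also agree with the first terms of the expansions in \cite{HPR,MRS2}. The error is $O(b^2)$, and $b\approx\rho$ tends to zero. Hence the medium becomes slower as the singularity forms.

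In \cite{Mu} the remainder is controlled by a Weinstein functional. Here such a functional loses a power of $\rho$. Moreover, it would not prevent the radiation from collapsing at the origin before the shell arrives. We need a bound on the radiation above the critical regularity.

To obtain it we use a Darboux transformation that conjugates the linearized flow to the free one. The underlying algebra is known. It is contained in Kaup's eigenfunctions \cite{Ka} and in the factorizations of \cite{CGNT}, and it was used for asymptotic stability by Martel \cite{Ma}; see also \cite{KMM}, and \cite{MP} for the nonlinear B\"acklund transformation. We normalize the transformation so that it is the identity ahead of the shell, up to exponentially small tails. It is then compatible with the boundary condition at $r=0$.

The transformed radiation $z$ solves a Schr\"odinger equation with no soliton potential. Since the shell accelerates, this equation has a nonlocal linear term of size $(T-t)^{-1}$, which is not integrable in time. The main observation is that this term is \emph{symmetric} in $\dot H^{3/5}$, up to commutators localized near the shell. Strichartz estimates show that the commutators are small on average. As a result, $\|z\|_{\dot H^{3/5}}$ is almost conserved up to the blow-up time.

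\medskip\noindent
{\bf Notation.} We fix $\sigma:=\frac35$ and write $D:=-i\pa$, $\Lambda f:=f+yf'$, $\check f(r):=f(-r)$ and $\cO f:=f-\check f$. For functions of $y$ we set
$$
\|f\|_+:=\|\cosh(y/4)f\|_{H^\sigma(\R)},\qquad\|f\|_-:=\|\sech(y/4)f\|_{H^\sigma(\R)},
$$
and $O_+(a)$ denotes a function with $\|\cdot\|_+\lesssim a$. Implicit constants depend only on $K$, and $\rho_*$ is chosen last. A quantity is \emph{negligible} if it is $O(e^{-c/\rho})$ for some $c>0$.

\medskip
Section \ref{S2} reduces Theorem A to three propositions. The two main ones are proved in Sections \ref{S3} and \ref{S4}. Corollary B is proved in Section \ref{S5}. The appendices contain the elementary estimates, the initial decomposition and the algebraic identities.

\section{Proof of Theorem A}\label{S2}

\noindent{\bf Step 0. Preliminaries.}
Let $L_0:=1-\pa_y^2$, $L_-:=L_0-Q^2$, $L_+:=L_0-3Q^2$, and
$$
Vf:=2Q^2f+Q^2\bar f,\qquad \cL f:=L_0f-Vf=L_+\re f+iL_-\ima f .
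$$
We also put
$$
\cN:=\operatorname{span}_\R\{Q',\Lambda Q,iQ,iyQ\},\qquad\omega(f,g):=\ima\int f\bar g .
$$
Then $\cL\cN\subset i\cN$, and $\omega$ is nondegenerate on $\cN$; see Appendix \ref{AB}.

Next, let
$$
\theta(y):=\frac{1+\tanh y}2,\qquad \ft(\xi):=\Big(\frac{1+i\xi}{1-i\xi}\Big)^2 .
$$
Note that $\theta'=Q^2/4$, $\theta(1-\theta)=Q^2/8$ and $\ft'=4i\ft/(1+\xi^2)$. We define the real-linear operators $Z:=1+\cK$ and $W$ by
\begin{align}
\cK f&:=(\ft(D)-1)(\theta f)+\cK_0f, & \cK_0f&:=-i(1-\pa)^{-2}(Q^2\ima f),\label{defK}\\
Wf&:=f+\theta(\ft^{-1}(D)-1)f+W_0f, & W_0f&:=-Q^2\re(1+\pa)^{-2}f.\label{defW}
\end{align}
Here $\ft(D)-1=4\pa(1-\pa)^{-2}$ and $\ft^{-1}(D)-1=-4\pa(1+\pa)^{-2}$.

\begin{lem}[Conjugation to the free flow]\label{conj}
For $f\in H^1(\R)$ one has $Z(i\cL f)=iL_0Zf$. If in addition $\omega(f,n)=0$ for all $n\in\cN$, then $f=WZf$.
\end{lem}

The proof is in Appendix \ref{AB}. We call \emph{admissible} a rational function $\fb(\xi)$ that is bounded on $\R$ and has no poles other than $\pm i$. We will often use that $M_p\fb(D)M_p^{-1}=\fb(\la D+\beta)$. The next lemma is proved in Appendix \ref{AA}.

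\begin{lem}[Weighted estimates]\label{wt}
Let $\fb$ be admissible, $\frac12<\nu\le\sigma$, $\mu\approx1$, $|\beta|\le1$ and $\rho\le1$.
\begin{enumerate}
\item[(a)] $\fb(D)$ is bounded on $L^\infty$, on $e^{\pm y/4}H^j$ for $j=0,1,2$, and for the norms $\|\cdot\|_\pm$. Moreover, $\|[\fb(D),\theta]f\|_+\lesssim\|f\|_-$.
\item[(b)] $\||D|^\sigma f\|_{L^1}\lesssim\|f\|_+$.
\item[(c)] $\|M_pf\|_{H^j}\lesssim\la^{-j}\|f\|_{H^j}$ for real $j\in[0,2]$, and
$\|M_p(\theta f)\|_{\dot H^\nu}\lesssim\|M_pf\|_{\dot H^\nu}+\la^{-\nu}\|f\|_-$.
\item[(d)] If $z$ is odd, then $\|M_p^{-1}z\|_-\lesssim\rho^{11/10}\|z\|_{\dot H^\sigma}$ and $\|M_p^{-1}z\|_-\lesssim\rho^{3/2}\|z\|_{\dot H^1}$.
\end{enumerate}
\end{lem}

In particular, $\cK_0f$ and $W_0f$ are $O_+(\|f\|_-)$.

\medskip\noindent{\bf Step 1. Decomposition of the solution.}
Let $u$ be as in Theorem A, and let $v=ru$. A \emph{decomposition} of $v$ on $[0,t_1]\subset[0,T)$ is a $C^1$ curve $p(t)$ such that
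\begin{equation}\label{orth}
w:=v-\cO R_p,\quad\ve:=M_p^{-1}w\qquad\hbox{satisfy}\qquad\omega(\ve,n)=0\ \hbox{ for all }n\in\cN .
\end{equation}
To a decomposition we attach the functions
\begin{equation}\label{defz}
k:=M_p\cK\ve,\qquad z:=w+\cO k .
\end{equation}
Both $w$ and $z$ are odd and belong to $C([0,t_1],H^1(\R))$. Our bootstrap assumptions are
\begin{gather}
\rho\le2\rho_0,\qquad\frac1{2K}\le\mu\le2K,\qquad|\beta-\beta_*|\le\frac1{10},\label{H1}\\
\|\ve\|_-\le b,\qquad\|w_r\|_{L^2}\le\la^{-1},\qquad\|z\|_{\dot H^\sigma}\le K^*.\label{H2}
\end{gather}
They imply $b\approx\rho$ and $\la\approx\rho^2$. Together with the conservation of mass, they also give
\begin{equation}\label{crude}
\|w\|_{L^2}+\|z\|_{H^\sigma}+\|z\|_{L^\infty}+\|\ve\|_{H^1}\lesssim1 .
\end{equation}

\begin{prop}[Initial decomposition]\label{P1}
There is $p(0)$ such that \eqref{orth} holds at $t=0$, and
\begin{gather*}
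\frac{|\rho(0)-\rho_0|+|\la(0)-\la_0|}{\la_0}+|\beta(0)-\beta_0|+\|\ve(0)\|_-\lesssim\rho_0^{3/2},\\
\|w_r(0)\|_{L^2}\lesssim\rho_0^{-1/2},\qquad\|z(0)\|_{\dot H^\sigma}\le C_0(K).
\end{gather*}
A decomposition on $[0,t_1]$, $0\le t_1<T$, that satisfies \eqref{H1} and $\|\ve\|_-\le b$ at $t_1$ extends to a larger interval.
\end{prop}

See Appendix \ref{AA} for the proof. We now fix $K^*:=C_0(K)+1$.

\medskip\noindent{\bf Step 2. Motion of the shell.}
In the next two statements we consider a decomposition that starts at $p(0)$ and satisfies \eqref{H1}--\eqref{H2} on $[0,t_1]$. The constants do not depend on $t_1$.

\begin{prop}[Dynamics of the parameters]\label{P2}
The derivative of $p$ is bounded by a fixed power of $\rho^{-1}$, and
\begin{equation}\label{par}
\rho_t=-\frac{2\beta}\la+O(1),\qquad\Big|\frac{\la_t}\la\Big|\lesssim\rho^{-3},\qquad|\mu_t|+|\beta_t|\lesssim\rho^{-2},\qquad|\beta-\beta_*|\lesssim\rho .
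\end{equation}
\end{prop}

In particular $\rho_t\approx-\rho^{-2}$, so that $|\mu(t)-\mu(t')|\lesssim|\rho(t)-\rho(t')|$.

\medskip\noindent{\bf Step 3. Estimates on the radiation.}
We write $\theta_p(r):=\theta((r-\rho)/\la)$.

\begin{prop}[Control of the radiation]\label{P3}
On $[0,t_1]$ one has
\begin{equation}\label{imp}
\|\ve\|_-\lesssim\rho^{11/10},\qquad\|w_r\|_{L^2}\lesssim\rho^{-13/8},\qquad\|z(t)\|_{\dot H^\sigma}^2\le\|z(0)\|_{\dot H^\sigma}^2+C\rho_0^{1/20}.
\end{equation}
In addition,
\begin{gather}
\|w\|_{H^{11/20}}+\int_0^{t_1}\|(i\pa_t+\pa_r^2)z\|_{L^2}\,dt\lesssim1,\label{imp2}\\
\big\|k-\theta_p\,(1-\ft^{-1})(\la D+\beta)z\big\|_{L^2}\lesssim\rho^{11/10}.\label{imp3}
\end{gather}
\end{prop}

\noindent{\bf Last step. End of proof of Theorem A.}
Let $t^*$ be the supremum of the times $t_1<T$ for which a decomposition starting at $p(0)$ and satisfying \eqref{H1}--\eqref{H2} exists on $[0,t_1]$. By Proposition \ref{P1}, $t^*>0$. For $\rho_*$ small, Propositions \ref{P2} and \ref{P3} strictly improve every inequality in \eqref{H1}--\eqref{H2}. Since $(\rho^3)_t\approx-1$, we have $t^*\lesssim\rho_0^3$. Moreover, by \eqref{par}, \eqref{imp} and \eqref{intQ},
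\begin{equation}\label{grad}
\|\nabla u\|_{L^2}^2=4\pi\int_0^\infty|v_r|^2=\frac{4\pi\mu}{\la^2}\Big(\frac83+O(\rho^{3/8})\Big).
\end{equation}
Suppose that $t^*<T$. Then \eqref{grad} bounds $\rho$ from below, so $p$ has a limit at $t^*$. By Proposition \ref{P1} and continuity, the decomposition and the bounds \eqref{H1}--\eqref{H2} extend beyond $t^*$, a contradiction. Hence $T=t^*\lesssim\rho_0^3$. By \eqref{grad} and the blow-up alternative, $\rho(t)\to0$ as $t\to T$.

It follows that $\mu(t)=\mu_*+O(\rho)$, with $|\mu_*-\mu_0|\lesssim\rho_0$. Then \eqref{par} gives $(\rho^3)_t=-6\beta_*\mu_*+O(\rho)$, and (1) follows. Assertion (2) follows from \eqref{imp} and \eqref{grad}.

By \eqref{imp2} and Duhamel's formula, $z(t)$ converges in $L^2$ to an odd function $z^*$, and $z^*\in H^\sigma$ by \eqref{crude}. We have $\theta_p\to{\bf 1}_{r>0}$ almost everywhere, and $\ft^{-1}(\la\xi+\beta)\to\ft(\beta_*)^{-1}$ for every $\xi$. By \eqref{imp3} and dominated convergence, $k\to(1-\ft(\beta_*)^{-1}){\bf 1}_{r>0}\,z^*$ in $L^2$. Therefore
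$$
w=z-\cO k\to\ft(\beta_*)^{-1}z^*\quad\hbox{ in }L^2 .
$$
Since $w$ is bounded in $H^{11/20}$, the convergence holds in $H^{1/2}$. We take $u^*:=\ft(\beta_*)^{-1}z^*/r$. Finally, $U_p$ is supported in $|x|\le2\rho$ and its mass tends to $16\pi\mu_*$. This proves (3). \qed

\section{Proof of Proposition \ref{P2}}\label{S3}

\noindent{\bf Step 1. The error of the approximate solution.}
Let $s$ be the rescaled time, $ds/dt=\la^{-2}$. Define $m=(m_1,\dots,m_4)$ by
\begin{align*}
m_1&:=\frac{\rho_s}\la+2\beta,& m_2&:=\gamma_s+\beta^2+\beta\frac{\rho_s}\la-1,\\
m_3&:=\frac{\la_s}\la+4\beta b,& m_4&:=\beta_s-\beta\frac{\la_s}\la-\frac43b .
\end{align*}
The system $m=0$ is the leading order dynamical system of \cite{Mu} for the medium $r^{-2}$. For $f=f(s,y)$, the chain rule gives
\begin{gather}
\la^2(i\pa_t+\pa_r^2)M_pf=M_p\big(if_s-L_0f+\Gamma f\big),\label{chain}\\
\Gamma f:=-im_1f'-m_2f+i\Big(\frac{\rho_s}\rho-\frac{\la_s}\la\Big)f+y\Big[\frac{\la_s}\la(D-\beta)+\beta_s\Big]f .\label{Gamma}
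\end{gather}
Since $\rho_s/\rho=b(m_1-2\beta)$, this can be written as
\begin{equation}\label{Gamma2}
\Gamma f=b\Gamma_0f-im_1(f'-bf)-m_2f-im_3\Lambda f+m_4yf,\qquad\Gamma_0f:=4i\beta\Lambda f-2i\beta f+\tfrac43yf .
\end{equation}
Write $R=R_p$, $M=M_p$, and set
$$
N:=r^{-2}|w|^2w,\qquad F:=(i\pa_t+\pa_r^2)R+r^{-2}|R+w|^2(R+w)-N .
$$
The function $F$ is supported in $[\rho/2,3\rho/2]$. By \eqref{veq} and oddness,
\begin{equation}\label{weq}
(i\pa_t+\pa_r^2)w=-\cO F-N .
\end{equation}
The Sobolev inequality in $\R^3$ gives the rough bound $\|N\|_{L^2}\lesssim\|w_r\|_{L^2}^3\lesssim\rho^{-6}$.

\begin{lem}[Decomposition of the error]\label{err}
One has $\la^2M^{-1}F=V\ve+H$, where
$$
H=-in_m+O_+(b^2+b|m|),\qquad n_m:=m_1Q'-im_2Q+m_3\Lambda Q+im_4yQ\in\cN .
$$
\end{lem}

\begin{proof}
Since $r=\rho(1+by)$, identity \eqref{chain} gives
$$
\la^2M^{-1}F=iP_s-L_0P+\Gamma P+(1+by)^{-2}\big(|P+\ve|^2(P+\ve)-|\ve|^2\ve\big).
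$$
On the support of $P$ we have $|by|\le\frac12$ and $(1+by)^{-2}=1-2by+O(b^2y^2)$. All derivatives of $P$ are $O(\langle y\rangle^2e^{-|y|})$, and the cutoff $\zeta$ only produces exponentially small errors. Since $|b_s|\lesssim b(b+|m|)$ and $|\beta_s|\lesssim b+|m|$, we have $P_s=O_+(b^2+b|m|)$. By \eqref{Gamma2}, the terms without $\ve$ therefore add up to
$$
b\big(-\cL P_1+\Gamma_0Q-2yQ^3\big)-in_m+O_+(b^2+b|m|).
$$
The bracket vanishes by \eqref{corr}. The terms linear in $\ve$ equal $V\ve+O_+(b\|\ve\|_-)$. The quadratic terms are $O_+(\|\ve\|_-^2)$, because $H^\sigma$ is an algebra and $\cosh^3(y/4)P$ is bounded in $W^{1,\infty}$. We conclude with $\|\ve\|_-\le b$.
\end{proof}

\noindent{\bf Step 2. Modulation equations.}
From \eqref{chain}, \eqref{weq} and Lemma \ref{err},
\begin{equation}\label{eeq}
i\ve_s-\cL\ve+\Gamma\ve=\Phi,\qquad\Phi:=-H+\la^2M^{-1}(\check F-N).
\end{equation}
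We take the real $L^2$ product of \eqref{eeq} with a fixed $n\in\cN$. The first two terms give zero, by \eqref{orth} and $\cL\cN\subset i\cN$. After an integration by parts, the third gives $O((b+|m|)b)$.

The function $M^{-1}\check F$ is supported in $y\le-1/b$, so it contributes $(1+|m|)$ times a negligible quantity. The contribution of $N$ from $y\le-1/(2b)$ is negligible by the rough bound. For $y\ge-1/(2b)$ we have
$$
|\la^2M^{-1}N|\le4|\ve|^3\lesssim b^3\cosh^3(y/4),
$$
which contributes $O(b^3)$. Hence $|\omega(n_m,n)|\lesssim b^2+b|m|$. Since $\omega$ is nondegenerate on $\cN$ and $b$ is small,
\begin{equation}\label{mod}
|m|\lesssim b^2,\qquad\|H\|_+\lesssim b^2 .
\end{equation}

\noindent{\bf Step 3. Study of the dynamical system.}
The estimates on $\rho_t$ and $\la_t$ in \eqref{par}, and the polynomial bound on $p_t$, follow from \eqref{mod}. Next,
$$
\frac{\mu_s}\mu=2bm_1-m_3=O(b^2),
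$$
which gives the bound on $\mu_t$. Let $\kappa:=\beta^2-\frac13$. Then $\beta_s=-4b\kappa+O(b^2)$ and $\rho_s/\rho=-2\beta b+O(b^3)$. Therefore $(\kappa\rho^{-4})_s=O(b^2\rho^{-4})$. Since $\rho_s\approx-b\rho$, this means that $|d(\kappa\rho^{-4})/d\rho|\lesssim\rho^{-4}$. We have $|\kappa(0)|\lesssim\rho_0$, so integration yields $|\kappa|\lesssim\rho$. It follows that $|\beta-\beta_*|\lesssim\rho$ and $|\beta_s|\lesssim b^2$. The proof of Proposition \ref{P2} is complete. \qed

\section{Proof of Proposition \ref{P3}}\label{S4}

Throughout this section we put $\eta:=M^{-1}z$. By Lemma \ref{wt}(d) and \eqref{H2},
\begin{equation}\label{eta}
\|\eta\|_-\lesssim\rho^{11/10}.
\end{equation}

\noindent{\bf Step 1. Recomposition of the remainder.}

\begin{lem}[Estimates on $w$ in terms of $z$]\label{inv}
One has $\|\ve\|_-\lesssim\rho^{11/10}$. For every admissible $\fb$,
\begin{equation}\label{pass}
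\fb(D)(\theta\ve)=\theta\,(\fb\ft^{-1})(D)\eta+O_+(\rho^{11/10}).
\end{equation}
Estimate \eqref{imp3} holds. Finally, for $\nu=\frac{11}{20}$ and $\nu=\sigma$,
\begin{equation}\label{wbounds}
\|w\|_{H^\nu}\lesssim\rho^{\frac{11}{10}-2\nu},\qquad\|w\|_{L^\infty}\lesssim1,\qquad\Big\|\frac{w-z}r\Big\|_{L^\infty}\lesssim\rho^{-1}.
\end{equation}
\end{lem}

\begin{proof}
The operator $\cK$ gains one derivative, and $e^{-y/4}\theta$, $e^{-y/4}Q^2$ are bounded in $W^{1,\infty}$. Thus Lemma \ref{wt}(a) and \eqref{crude} give
\begin{equation}\label{left}
\|e^{-y/4}\cK\ve\|_{H^2}\lesssim\|\ve\|_{H^1}\lesssim1 .
\end{equation}
In particular, $k$ is negligible in $H^2(r<\rho/2)$.

By \eqref{defz}, $Z\ve=M^{-1}(w+k)=\eta+M^{-1}\check k$. Hence Lemma \ref{conj} and \eqref{orth} give
$$
\ve=W\eta+\ve^\flat,\qquad\ve^\flat:=WM^{-1}\check k .
$$
The reflection $r\mapsto-r$ reads $y\mapsto-y-2/b$. So \eqref{left} and the boundedness of $W$ on $e^{-y/4}H^1$ imply
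$$
\|e^{y/4}\ve^\flat\|_{H^1}\lesssim e^{-1/(2b)} .
$$
Consequently $\|\ve^\flat\|_-$, $\|\theta\ve^\flat\|_+$ and $\|\ve^\flat\|_{H^1(y>-1/b)}$ are negligible. The first of these bounds and \eqref{eta} give $\|\ve\|_-\lesssim\rho^{11/10}$.

From \eqref{defW} and $\theta^2=\theta-Q^2/8$ we obtain $\theta W\eta=\theta\,\ft^{-1}(D)\eta+O_+(\|\eta\|_-)$. We apply $\fb(D)$ and commute it with $\theta$ by Lemma \ref{wt}(a). This gives \eqref{pass}. The choice $\fb=\ft-1$ yields
$$
\cK\ve=\theta(1-\ft^{-1})(D)\eta+O_+(\rho^{11/10}),
$$
and \eqref{imp3} follows. By Lemma \ref{wt}(c), the same formula gives $\|k\|_{\dot H^\nu}\lesssim\|z\|_{\dot H^\nu}+\la^{-\nu}\rho^{11/10}$. This proves the first bound in \eqref{wbounds}.

The region $r>0$ is $y>-1/b$. There $w=MW\eta$, up to a negligible term in $L^\infty$. Since $W$ and $\cK$ are bounded on $L^\infty$ and $w$ is odd, \eqref{crude} gives $\|w\|_{L^\infty}+\|k\|_{L^\infty}\lesssim1$. Thus $|\cO k(r)/r|\lesssim\rho^{-1}$ for $|r|\ge\rho/2$. For $|r|\le\rho/2$ this quotient is at most $2\|k_r\|_{L^\infty(r<\rho/2)}$, which is negligible.
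\end{proof}

\noindent{\bf Step 2. The transformed equation.}
Consider the real symbol
$$
g(\xi):=\frac{4\xi}{1+(\xi+\beta)^2}.
$$

\begin{lem}[Equation for $z$]\label{zlem}
The function $z$ solves
\begin{equation}\label{zeq}
(i\pa_t+\pa_r^2)z=-\frac{\la_t}\la\,\cO\big(\theta_p\,g(\la D)z\big)+f_1+f_2,
\end{equation}
where $f_1,f_2$ are odd and satisfy
\begin{gather}
\||D|^\sigma f_1\|_{L^1}\lesssim\rho^{-11/5},\qquad\|f_1\|_{L^2}+\la^\sigma\|f_1\|_{\dot H^\sigma}\lesssim\rho^{-2},\label{f1}\\
\|f_2\|_{H^\sigma}\lesssim\rho^{-1/10}\|z/r\|_{L^\infty}^2+\rho^{-27/10}.\label{f2}
\end{gather}
\end{lem}

\begin{proof}
Let $\cK^\sharp f:=-i\cK(if)$. Then
$$
\cK^\sharp f=(\ft(D)-1)(\theta f)+\cK_0^\sharp f,\qquad\cK_0^\sharp f:=-(1-\pa)^{-2}(Q^2\re f).
$$
Since $Q^2\le8\theta$, we have
\begin{equation}\label{smooth}
\|\cK^\sharp f\|_{H^1}\lesssim\|\theta f\|_{L^2}.
\end{equation}
By \eqref{eeq} and Lemma \ref{conj}, $i\pa_sZ\ve=L_0Z\ve+(1+\cK^\sharp)(\Phi-\Gamma\ve)$. We subtract \eqref{eeq} and get
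$$
(i\pa_s-L_0+\Gamma)\cK\ve=V\ve+\cK^\sharp\Phi+\mathcal C\ve,\qquad\mathcal C:=\Gamma\cK-\cK^\sharp\Gamma .
$$
Now we use \eqref{chain} to compute $(i\pa_t+\pa_r^2)\cO k$, and we add \eqref{weq}. The terms $V\ve$ cancel, and we are left with
\begin{equation}\label{zeq0}
(i\pa_t+\pa_r^2)z=-N+\la^{-2}\cO M\big[\mathcal C\ve-H-\cK^\sharp H\big]+\cO M\cK^\sharp M^{-1}(\check F-N).
\end{equation}

Let us compute $\mathcal C\ve$. We have
$$
\mathcal C\ve=[\Gamma,\ft(D)](\theta\ve)+(\ft(D)-1)[\Gamma,\theta]\ve+(\Gamma\cK_0-\cK_0^\sharp\Gamma)\ve .
$$
By \eqref{mod}, $\Gamma$ is a combination of $1$, $\pa$, $y$ and $y\pa$ with coefficients $O(b)$. The last two terms contain a factor $Q^2$, which absorbs the powers of $y$. In the last one, the derivative in $\Gamma$ is absorbed by $(1-\pa)^{-2}$. Hence both are $O_+(b\|\ve\|_-)=O_+(b^2)$.

For the first term, \eqref{Gamma} and $[y,\ft(D)]=i\ft'(D)$ give
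$$
[\Gamma,\ft(D)]=-\Big[\frac{\la_s}\la(D-\beta)+\beta_s\Big]\frac{4}{1+D^2}\,\ft(D).
$$
By \eqref{pass}, the factor $\ft(D)$ cancels, and
$$
\mathcal C\ve=-\frac{\la_s}\la\,\theta\,g(D-\beta)\eta-4\beta_s\,\theta\,(1+D^2)^{-1}\eta+O_+(b^2).
$$
The first term produces the first term of \eqref{zeq}.

We collect all the $O_+(b^2)$ terms of the bracket in \eqref{zeq0}, including $H$ and $\cK^\sharp H$, into $f_1=\la^{-2}\cO M[O_+(b^2)]$. By Lemma \ref{wt}(b) and scaling,
$$
\||D|^\sigma f_1\|_{L^1}\lesssim\la^{-2}\cdot b^{-1}\la^{1-\sigma}\cdot b^2\approx\rho^{-11/5}.
$$
The other bounds in \eqref{f1} follow from Lemma \ref{wt}(c).

The remaining terms form $f_2$, and we estimate them in $H^\sigma$. By Lemma \ref{wt}(c), \eqref{par} and \eqref{eta}, the term containing $\beta_s$ is $O(\rho^{-2}\rho^{-1/10})$. The term containing $\check F$ is negligible by \eqref{smooth}. In $\R^3$ one has $\||\phi|^2\phi\|_{H^\sigma}\lesssim\|\phi\|_{L^\infty}^2\|\phi\|_{H^\sigma}$. We apply this to $\phi=w/r$ and use \eqref{wbounds}:
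$$
\|N\|_{H^\sigma}\lesssim\rho^{-1/10}\big(\|z/r\|_{L^\infty}^2+\rho^{-2}\big).
$$
Finally, $|N|\lesssim r^{-2}$ by \eqref{wbounds}, and $\theta_pN$ is negligible in $L^2(r<\rho/2)$. So \eqref{smooth} gives
$$
\|M\cK^\sharp M^{-1}N\|_{H^\sigma}\lesssim\la^{-\sigma}\|\theta_pN\|_{L^2}\lesssim\rho^{-6/5}\rho^{-3/2}=\rho^{-27/10}.
$$
This proves \eqref{f2}.
\end{proof}

\noindent{\bf Step 3. Almost conservation of the $\dot H^\sigma$ norm.}
Let $h:=|D|^\sigma z$. On odd functions we define
$$
G:=-\frac{\la_t}{2\la}\,\cO\big(\theta_p\,g(\la D)+g(\la D)\theta_p\big).
$$
The operator $\frac12\cO$ is the orthogonal projection onto odd functions, and $g$ is real. Hence $G$ is \emph{symmetric} on the odd functions of $L^2$. Its norm is $O(\rho^{-3})$.

\begin{lem}[Symmetry of the nonlocal term]\label{sym}
One has
\begin{equation}\label{heq}
(i\pa_t+\pa_r^2)h=Gh+f_0+|D|^\sigma f_1+|D|^\sigma f_2,\qquad\|f_0\|_{L^2}\lesssim\rho^{-2}\|h\|_{L^\infty}.
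\end{equation}
\end{lem}

\begin{proof}
We apply $|D|^\sigma$ to \eqref{zeq}. Then $f_0=-\frac{\la_t}\la\cO(Bh)$, where, in the variable $y$,
$$
B=[|D|^\sigma,\theta]\,g(D)|D|^{-\sigma}+\tfrac12[\theta,g(D)].
$$
We claim that $B$ is bounded from $L^\infty_y$ to $L^2_y$. Going back to the variable $r$, the claim gives $\|f_0\|_{L^2}\lesssim\rho^{-3}\la^{1/2}\|h\|_{L^\infty}$, as desired.

Since $g(0)=0$, the part of $g(\xi)|\xi|^{-\sigma}$ localized at $|\xi|\approx2^j$ has a kernel of $L^1$ norm $O(\min(2^{j(1-\sigma)},2^{-j(1+\sigma)}))$. Thus $g(D)|D|^{-\sigma}$ is bounded on $L^\infty$. Next,
$$
\big|[|D|^\sigma,\theta]f(y)\big|\lesssim\|f\|_{L^\infty}\int\frac{|\theta(y)-\theta(y')|}{|y-y'|^{1+\sigma}}\,dy'\lesssim\langle y\rangle^{-\sigma}\|f\|_{L^\infty},
$$
and $\langle y\rangle^{-\sigma}\in L^2$ because $\sigma>\frac12$. Lastly, the kernel of $g(D)$ is $O(e^{-|y|})$, so $|[\theta,g(D)]f|\lesssim e^{-|y|/2}\|f\|_{L^\infty}$. The claim follows.
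\end{proof}

For an interval $I$, let
$$
\mathcal S(I):=\|h\|_{L^4_IL^\infty}+\|z/r\|_{L^{20/9}_IL^\infty}.
$$
We need the following Strichartz estimate. If $(i\pa_t+\pa_r^2)h=a_1+a_2$ on $I=[t',t'']$, with $a_1,a_2$ odd, then
\begin{equation}\label{str}
\mathcal S(I)\lesssim\|h(t')\|_{L^2}+\|a_1\|_{L^1_IL^2}+\|a_2\|_{L^{4/3}_IL^1}.
\end{equation}
For the first norm in $\mathcal S$, this is the usual one dimensional estimate \cite{Caz}. For the second, suppose first that $a_1=a_2=0$. Then $\phi=z/r$ is a free wave in $\R^3$. We combine the Gagliardo--Nirenberg inequality
$$
\|\phi\|_{L^\infty}\lesssim\||D|^\sigma\phi\|_{L^2}^{1/10}\,\||D|^\sigma\phi\|_{L^6}^{9/10}
$$
with the $L^2_tL^6_x$ estimate of \cite{KT}. The term $a_1$ is then handled by Minkowski's inequality. The term $a_2$ is handled by the dual one dimensional estimate and the Christ--Kiselev lemma \cite{CK}, which applies because $\frac43<\frac{20}9$.

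Since $u\in L^2_{loc}L^\infty$, \eqref{wbounds} shows that $z/r\in L^2([0,t_1],L^\infty)$. By Lemma \ref{zlem}, the right-hand side of \eqref{heq} then belongs to $L^1([0,t_1],L^2)$. In particular $\mathcal S([0,t_1])$ is finite.

Let $\rho_j:=2^{-j}\rho(0)$ for $j\ge0$, and let $I_j$ be the set of $t\in[0,t_1]$ such that $\rho_{j+1}\le\rho(t)\le\rho_j$. By \eqref{par}, $I_j$ is an interval of length $O(\rho_j^3)$. For any interval $I\subset I_j$, H\"older's inequality in time gives
\begin{equation}\label{four}
\begin{aligned}
\|Gh\|_{L^1_IL^2}&\lesssim1, & \|f_0\|_{L^1_IL^2}&\lesssim\rho_j^{1/4}\mathcal S(I),\\
\||D|^\sigma f_1\|_{L^{4/3}_IL^1}&\lesssim\rho_j^{1/20},\qquad & \|f_2\|_{L^1_IH^\sigma}&\lesssim\rho_j^{1/5}\mathcal S(I)^2+\rho_j^{3/10}.
\end{aligned}
\end{equation}
Here we used $\|h\|_{L^2}\le K^*$, $|I|^{3/4}\lesssim\rho_j^{9/4}$ and $\|z/r\|_{L^2_IL^\infty}^2\le|I|^{1/10}\mathcal S(I)^2$. By \eqref{str},
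$$
\mathcal S(I)\lesssim1+\rho_j^{1/4}\mathcal S(I)+\rho_j^{1/5}\mathcal S(I)^2 .
$$
The quantity $\mathcal S(I)$ is continuous in the endpoints of $I$ and vanishes when $I$ is a point. For $\rho_*$ small we conclude that $\mathcal S(I_j)\lesssim1$, uniformly in $j$.

We now use the $L^2$ identity for \eqref{heq}. The term $Gh$ does not contribute, by symmetry. Hence, for $t',t''\in I_j$,
\begin{align*}
\big|\|h(t'')\|_{L^2}^2-\|h(t')\|_{L^2}^2\big|&\lesssim\big\|f_0+|D|^\sigma f_2\big\|_{L^1_{I_j}L^2}\|h\|_{L^\infty_{I_j}L^2}+\||D|^\sigma f_1\|_{L^{4/3}_{I_j}L^1}\|h\|_{L^4_{I_j}L^\infty}\\
&\lesssim\rho_j^{1/20}.
\end{align*}
Summing in $j$, we obtain the last estimate in \eqref{imp}.

Since $|g(\xi)|\lesssim|\xi|^\sigma$, the first term on the right of \eqref{zeq} is $O(\rho^{-3}\la^\sigma)=O(\rho^{-9/5})$ in $L^2$. With \eqref{f1} and \eqref{four}, this gives $\|(i\pa_t+\pa_r^2)z\|_{L^1_{I_j}L^2}\lesssim\rho_j^{1/5}$. We sum in $j$ and recall \eqref{wbounds} with $\nu=\frac{11}{20}$. This proves \eqref{imp2}.

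\medskip\noindent{\bf Final Step. Use of the energy.}
It remains to estimate $w_r$. We have $E[u]=2\pi\mathcal E[v]$, where
$$
\mathcal E[v]:=\int_0^\infty\Big(|v_r|^2-\frac{|v|^4}{2r^2}\Big)dr .
$$
By \eqref{intQ} and $|\beta-\beta_*|\lesssim\rho$,
$$
\mathcal E[R]=\frac\mu{\la^2}\Big(\frac43+4\beta^2-\frac83+O(b)\Big)=O(\rho^{-3}).
$$
In $\mathcal E[R+w]$, the terms containing both $R$ and $w$ are $O(\la^{-2}\|\ve\|_-)=O(\rho^{-3})$; in the gradient term we integrate by parts once. By the embedding $\dot H^{3/4}(\R^3)\subset L^4$, interpolation, \eqref{wbounds} and \eqref{H2},
$$
\int_0^\infty\frac{|w|^4}{r^2}\,dr\lesssim\|w\|_{\dot H^\sigma}^{5/2}\|w\|_{\dot H^1}^{3/2}\lesssim\rho^{-1/4}\rho^{-3}.
$$
Therefore, for all $t\in[0,t_1]$,
$$
\Big|\mathcal E[v]-\int_0^\infty|w_r|^2dr\Big|\lesssim\rho^{-13/4}.
$$
At $t=0$, this and Proposition \ref{P1} give $|\mathcal E[v]|\lesssim\rho_0^{-13/4}$. The energy is conserved and $\rho\le2\rho_0$, so $\|w_r\|_{L^2}^2\lesssim\rho^{-13/4}$. The proof of Proposition \ref{P3} is complete. \qed

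\section{Proof of Corollary B}\label{S5}

The statement is invariant under scaling, so we may use the normalization of \cite{HPR}. We recall what is proved there; see Section 1 and Proposition 2.1 of that paper. The solution $\psi$ solves $i\psi_t+\Delta\psi+2|\psi|^2\psi=0$ for small $t>0$. Up to an error bounded in $H^1(\R^3)$ as $t\to0$, it equals
$$
e^{i\vartheta(t)+iq'(t)r/2}\,\ell^{-1}\big(\sech y+t^{1/3}\chi_1(y)+t^{2/3}\chi(t,y)\big),\qquad y=\frac{r-q}{\ell},
$$
smoothly cut off to $|r-q|\le q/100$. Here $|\chi|+|\chi_y|\lesssim e^{-|y|/2}$. With $q_0=12^{1/6}$, the functions $q$, $q'$ and $\ell$ are equal to $q_0t^{1/3}$, $\frac13q_0t^{-2/3}$ and $q^2$, up to factors $1+O(t^{2/3})$. For some real constants $c_0,c_1$,
$$
\chi_1=-\frac{q_0}3(y^2\sech y)'+i\frac{q_0^4}6y^2\sech y+c_1\sech'y+ic_0\sech y .
$$

The corresponding solution of \eqref{NLS} is $u^\sharp(T^\sharp-t)=\sqrt2\,\bar\psi(t)$. Take $\rho=q$, $\la=\ell$, $\beta=q'\ell/2$ and $\gamma=-\vartheta-qq'/2$. Then
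$$
b=q_0t^{1/3}(1+O(b^2)),\qquad\mu=1+O(b^2),\qquad\beta=\frac{q_0^3}6+O(b^2)=\beta_*+O(b^2).
$$
Multiplication by $r=\rho(1+by)$ adds the term $byQ$ to the profile, and $yQ-\frac13(y^2Q)'=\re P_1$. Hence, for some real constants $c,c'$,
$$
ru^\sharp=M_p\big(P+b(cQ'+ic'Q)+O_{H^1}(b^2)\big)+O_{H^1}(1)\qquad\hbox{on }r>0 .
$$
The term $b(cQ'+ic'Q)$ is removed by changing $\rho$ by $O(b\la)$ and $\gamma$ by $O(b)$, at the price of another error $O_{H^1}(b^2)$ in the profile. By Lemma \ref{wt}(c), such an error has size $O(b^2/\la)=O(1)$ in $H^1$.

We have shown that, for some fixed $K$ and every $t_1$ close to $T^\sharp$, the function $u^\sharp(t_1)$ satisfies \eqref{hyp} with some $p_0=p_0(t_1)$, and $\rho_0\to0$ as $t_1\to T^\sharp$. Fix such a $t_1$. If $u_0$ is close enough to $u^\sharp(0)$, continuous dependence shows that $u(t_1)$ satisfies \eqref{hyp} with the same $p_0$. Theorem A then applies to $u$ and to $u^\sharp$ from time $t_1$. Their blow-up times differ by at most $C\rho_0^3$, and their values of $\mu_*$ by at most $2C\rho_0$. Since $\rho_0$ can be taken arbitrarily small, the corollary follows. \qed

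\appendix

\section{Proofs of Lemma \ref{wt} and Proposition \ref{P1}}\label{AA}

\begin{proof}[Proof of Lemma \ref{wt}]
(a) The operator $\fb(D)$ is a multiple of the identity plus a convolution whose kernel is $O(\langle a\rangle^Ce^{-|a|})$. Translation by $a$ has norm $O(e^{|a|/4})$ on each of the spaces considered, which gives the boundedness. Multiplication by a $W^{1,\infty}$ function is bounded on $H^\sigma$. The commutator estimate follows, since
$$
y\mapsto\cosh\Big(\frac y4\Big)\cosh\Big(\frac{y-a}4\Big)\big(\theta(y-a)-\theta(y)\big)
$$
has $W^{1,\infty}$ norm $O(e^{|a|/4})$. To see this, treat separately the cases where $y$ and $y-a$ have equal and opposite signs.

(b) Since $|\xi|^{\sigma-1}\in L^2_{loc}$,
$$
\||D|^\sigma f\|_{L^1}\lesssim\||\xi|^\sigma\hat f\|_{H^1}\lesssim\|f\|_{H^\sigma}+\|yf\|_{H^\sigma}+\|f\|_{L^1}\lesssim\|f\|_+ .
$$

(c) We have $\|M_pf\|_{\dot H^j}=\mu^{1/2}\la^{-j}\|e^{-i\beta y}f\|_{\dot H^j}$, which gives the first bound. Let $\varphi$ be bounded, with $|\varphi'|\lesssim e^{-|y|/4}$. Then
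$$
\int\frac{|\varphi(y)-\varphi(y')|^2}{|y-y'|^{1+2\nu}}\,dy'\lesssim\langle y\rangle^{-2\nu}.
$$
We use the difference quotient formula for the $\dot H^\nu$ norm, and Hardy's inequality $\||y|^{-\nu}(f-f(0))\|_{L^2}\lesssim\|f\|_{\dot H^\nu}$, valid for $\frac12<\nu<1$. We obtain
\begin{equation}\label{hardy}
\|\varphi f\|_{\dot H^\nu}\lesssim\|f\|_{\dot H^\nu}+\|\langle y\rangle^{-\nu}f\|_{L^2}\lesssim\|f\|_{\dot H^\nu}+|f(0)|.
\end{equation}
The second bound follows with $\varphi=\theta$, since $|f(0)|\lesssim\|f\|_-$.

(d) Let $f(y):=bz(\rho+\la y)$, and let $\nu=\sigma$ or $\nu=1$. We have $\|f\|_{\dot H^\nu}=b\la^{\nu-1/2}\|z\|_{\dot H^\nu}$. Since $z(0)=0$, Morrey's inequality gives $|f(0)|\lesssim b\rho^{\nu-1/2}\|z\|_{\dot H^\nu}$. Moreover $\|e^{i\beta y}f\|_-\lesssim\|f\|_{\dot H^\nu}+|f(0)|$. This is clear for $\nu=1$, and for $\nu=\sigma$ it follows from \eqref{hardy} with $\varphi=e^{i\beta y}\sech(y/4)$. We conclude using $b\approx\rho$ and $\la\lesssim\rho$.
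\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $\bar p$ satisfy \eqref{H1}, let $\bar\ve:=M_{\bar p}^{-1}(v-\cO R_{\bar p})$, and suppose that $\delta:=\|\bar\ve\|_-$ is small. For $a\in\R^4$ small, write
$$
p=(\bar\rho+\bar\la a_1,\ \bar\la e^{a_2},\ \bar\beta+a_3,\ \bar\gamma+a_4).
$$
Then
$$
M_p^{-1}(v-\cO R_p)=M_p^{-1}M_{\bar p}\bar\ve+M_p^{-1}\cO(R_{\bar p}-R_p).
$$
We pair this identity with a basis of $\cN$ through $\omega$. Moving the change of variables onto the test functions, we see that the first term contributes $O(\delta)$ in $C^2$, as a function of $a$. The contribution of the second term is bounded in $C^2$ and vanishes at $a=0$. Up to $O(\bar b)$, its partial derivatives at $a=0$ are the pairings of
$$
Q'-i\bar\beta Q,\qquad\Lambda Q-i\bar\beta yQ,\qquad iyQ,\qquad-iQ .
$$
These functions form a basis of $\cN$, on which $\omega$ is nondegenerate. By the inverse function theorem, \eqref{orth} has a locally unique solution $a$, and $|a|\lesssim\delta$. It is a $C^1$ function of $v\in H^{-1}$, and $v\in C^1([0,T),H^{-1})$. This proves the extension property.

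At $t=0$ we take $\bar p=p_0$. The odd function $w_0:=v(0)-\cO R_{p_0}$ is bounded in $H^1$, so $\delta\lesssim\rho_0^{3/2}$ by Lemma \ref{wt}(d). This gives the estimates on $p(0)$, and also
$$
\|R_{p(0)}-R_{p_0}\|_{H^j}\lesssim\la_0^{-j}\rho_0^{3/2},\qquad0\le j\le1 .
$$
Hence $\|w(0)\|_{H^\sigma}\lesssim1$ and $\|w_r(0)\|_{L^2}\lesssim\rho_0^{-1/2}$. Using Lemma \ref{wt}(d) for $w_0$ once more, we get $\|\ve(0)\|_-\lesssim\rho_0^{3/2}$. Finally, by \eqref{defK} and Lemma \ref{wt}(c),
$$
\|k(0)\|_{\dot H^\sigma}\lesssim\|w(0)\|_{\dot H^\sigma}+\la_0^{-\sigma}\|\ve(0)\|_-\lesssim1 .
$$
None of these constants involves $K^*$.
\end{proof}

\section{Identities for the soliton and its linearization}\label{AB}

Direct computation gives
\begin{equation}\label{intQ}
\int Q^2=4,\qquad\int Q'^2=\frac43,\qquad\int Q^4=\frac{16}3,
\end{equation}
and
$$
L_+Q'=0,\qquad L_+\Lambda Q=-2Q,\qquad L_-Q=0,\qquad L_-(yQ)=-2Q'.
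$$
Thus $\cL\cN\subset i\cN$. We have $\omega(Q',iyQ)=2$ and $\omega(\Lambda Q,iQ)=-2$, while the other pairings between basis elements vanish. So $\omega$ is nondegenerate on $\cN$. Next,
$$
L_+(yQ)=-2Q'-2yQ^3,\quad L_+(y^2Q')=-2Q'-4yQ+4yQ^3,\quad L_-(y^2Q)=-2Q-4yQ'.
$$
Therefore
\begin{equation}\label{corr}
\cL P_1=\tfrac43yQ-2yQ^3+2i\beta(Q+2yQ')=\Gamma_0Q-2yQ^3 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{conj}]
Let $\tau:=\tanh y$ and $J:=\pa+\tau=Q\pa Q^{-1}$. Put $S_-:=J^2$ and $S_+:=J^2+Q^2$. Since $J^2=\pa^2+2\tau\pa+1$, we have
$$
S_+=(1-\pa)^2+4\pa\theta,\qquad S_+^*=(1+\pa)^2-4\theta\pa,
$$
where $\pa\theta$ denotes a composition of operators. Hence \eqref{defK} and \eqref{defW} read
$$
Z=(1-\pa)^{-2}(S_+\re+iS_-\ima),\qquad W=(S_-^*\re+iS_+^*\ima)(1+\pa)^{-2}.
$$
One checks that
$$
J^*J=L_-,\qquad JJ^*=L_0,\qquad JL_0=L_0J-Q^2J^* .
$$
It follows that $S_+J^*=L_0J$, and therefore
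\begin{equation}\label{alg}
S_+L_-=L_0S_-,\qquad S_+S_-^*=L_0^2=S_-S_+^* .
\end{equation}
Next, let $\varphi:=Q^2$. Then $\varphi'=-2\tau\varphi$, $\varphi''=4\varphi-3\varphi^2$ and $\tau^2=1-\varphi/2$. Thus
$$
\varphi L_-f+2J^2(\varphi f)+L_0(\varphi f)=(2\varphi'+4\tau\varphi)f'+(\varphi''+4\tau\varphi'+4\varphi-\varphi^2)f=0 .
$$
Since $L_+=J^*J-2Q^2$, we deduce that
$$
S_-L_+=JL_0J-2J^2Q^2=L_0J^2-Q^2L_--2J^2Q^2=L_0S_+ .
$$
This identity and the first one in \eqref{alg} give $Z(i\cL f)=iL_0Zf$. The second one in \eqref{alg} gives $ZW=1$.

We have $S_-=Q\pa^2Q^{-1}$ and $S_+=Q(\pa^2+Q^2)Q^{-1}$. The kernel of $\pa^2+Q^2$ is spanned by $\tau$ and $y\tau-1$. Hence
$$
\ker S_-=\operatorname{span}\{Q,yQ\},\qquad\ker S_+=\operatorname{span}\{Q',\Lambda Q\},\qquad\ker Z=\cN .
$$
Integrating by parts, we also get $\omega(Wf,n)=0$ for all $f\in L^2$ and $n\in\cN$. Now assume that $\omega(f,n)=0$ for all $n\in\cN$. Then $f-WZf$ lies in $\ker Z=\cN$ and is $\omega$-orthogonal to $\cN$. So it is zero.
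\end{proof}

\end{document}
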